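\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\title{Short Witnesses for Random 3-SAT below the Feige--Kim--Ofek Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Feige, Kim and Ofek proved in 2006 that a random 3-SAT formula with $n$ variables and $Cn^{7/5}$ clauses has a polynomial-size witness of unsatisfiability, for a large constant $C$. To our knowledge this density has not been lowered since. Below it, the shortest known witnesses have size at least $\exp(n^{1/5-o(1)})$.

We show that there is no such jump. For every $\varepsilon>0$, random formulas with $\varepsilon n^{7/5}$ clauses have witnesses of polynomial size $n^{O(\varepsilon^{-5/2})}$. For every $\varepsilon>0$ and every number of clauses $6n\le m\le n^{7/5}$, they have witnesses of size
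\[
\exp\bigl(O(n^{7/2+\varepsilon}/m^{5/2})\bigr).
\]
The best known refutation algorithms give $\exp(\widetilde O(n^3/m^2))$, so the exponent improves by a factor of almost $\sqrt{m/n}$. Our verifiers are deterministic, uniform, and sound on every formula.

The witnesses are lists of $2$-regular subhypergraphs whose low-order statistics prove that no small set of constraints meets all of them. We obtain the lists from rooted hypergraph counts and layered hypergraph families, adapting the approach of Mao to noisy $k$-XOR.
\end{abstract}

\tableofcontents

\section{Introduction}

A random 3-SAT formula with $n$ variables and $m\ge 6n$ clauses is unsatisfiable with high probability. Proving this for a given formula appears to be much harder. Polynomial-time refutation is known when $m$ is of order $n^{3/2}$ \cite{FO07,AOW15}. For smaller $m$, spectral methods take time $\exp(\widetilde O(n^3/m^2))$ \cite{RRS17,GKM22,SH26}, and the sum-of-squares hierarchy needs degree $\widetilde\Omega(n^3/m^2)$ \cite{KMOW17}.

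One can instead ask whether a short proof \emph{exists}, however hard it is to find. This is the average-case form of the question whether $\mathsf{NP}=\mathsf{coNP}$. Feige, Kim and Ofek \cite{FKO06} showed that polynomial-size witnesses exist once $m\ge Cn^{7/5}$, well inside the range where no efficient algorithm is known.

Their argument compares two quantities. Read each clause as a parity constraint. A spectral certificate shows that a satisfying assignment violates at most a fraction $\eta\asymp\sqrt{n/m}$ of the parities. The parity system also contains many disjoint inconsistent subsystems of size $\ell\asymp n^3/m^2$, and each of them forces a violation. This is a contradiction when
\[
\eta\ell\asymp n^{7/2}/m^{5/2}
\]
is a small constant. When $\eta\ell$ is large, the assignment can afford a violation in every subsystem of the packing, and the argument gives nothing. We know of no earlier witness in that range that is shorter than the transcript of a refutation algorithm. This leaves two questions.

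\begin{question}\label{q:one}
Do polynomial-size witnesses exist at $m=\varepsilon n^{7/5}$ for every $\varepsilon>0$, or is there a critical constant?
\end{question}

\begin{question}\label{q:two}
Does the witness size grow gradually below $n^{7/5}$? In particular, for every $\delta>0$, are there witnesses of size $\exp(n^{\delta})$ at a density polynomially smaller than $n^{7/5}$?
\end{question}

We prove that there is no critical constant and that the growth is gradual. In both results the logarithm of the witness size is governed by $\eta\ell$, the number of violations that a typical subsystem may contain.

\subsection{Our results}

\begin{definition}[Witnesses]
A \emph{random formula} has $m$ independent clauses. Each has three distinct uniformly random variables and independent uniform signs. A \emph{verifier} is a deterministic algorithm that reads a formula and a string, and never accepts a satisfiable formula. We say that there are \emph{witnesses of size $S$} if some verifier runs in time at most $S$ and, with probability $1-o(1)$ over the formula, accepts some string.
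\end{definition}

\begin{theorem}\label{thm:poly}
For every fixed $0<\varepsilon\le1$, random formulas with $m\ge\varepsilon n^{7/5}$ clauses have witnesses of size $n^{O(\varepsilon^{-5/2})}$. The constant in the exponent is absolute.
\end{theorem}

\begin{theorem}\label{thm:subexp}
For every fixed $\varepsilon>0$ and all $6n\le m\le n^{7/5}$, random formulas have witnesses of size $\exp(O(n^{7/2+\varepsilon}/m^{5/2}))$.
\end{theorem}

For $m=n^{7/5-\gamma}$ with $0<\gamma<2/5$, the logarithm of the size falls from $n^{1/5+2\gamma+o(1)}$ to $n^{5\gamma/2+\varepsilon}$. The new exponent tends to zero with $\gamma$ and $\varepsilon$, which answers Question~\ref{q:two}. At $m=n^{1.3}$, for example, it is $0.25+\varepsilon$ in place of $0.4$.

\paragraph{What is not proved.}
For polynomial size we gain an arbitrary constant factor in $m$. We do not obtain polynomial-size witnesses at $m=o(n^{7/5})$. We also give no efficient way to find the witnesses.

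\subsection{Related work}

\paragraph{Nondeterministic refutation.}
The closest work is \cite{FKO06}, and we keep its passage from clauses to parities, which builds on \cite{Fei02}. M\"uller and Tzameret \cite{MT14} turned those witnesses into $\mathsf{TC}^0$-Frege proofs. Guruswami, Kothari and Manohar \cite{GKM22} extended them to smoothed formulas with polylogarithmically more clauses; see also \cite{HKM23}. These works stay at or above the density $n^{7/5}$. At constant density, Uezato and Sonoda \cite{US26} give refutations of size $2^{O(n/\log\log n)}$. Theorem~\ref{thm:subexp} gives nothing new in that regime.

\paragraph{Hypergraph statistics.}
Mao \cite{Mao26}, building on Li's work on tensor PCA \cite{Li25}, solves noisy $k$-XOR by summing characters over a large family of $2$-regular hypergraphs. Widening the gadgets that form the family makes it large enough to offset any constant loss in density. Overlap estimates then show that the sum and its rooted versions concentrate. We use this idea to construct proofs. Mao needs color coding to evaluate the sum. We do not, since our prover is computationally unbounded. Schmidhuber and Hastings \cite{SH26} obtain a tradeoff without logarithmic losses from the Kikuchi hierarchy, including for refutation.

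\paragraph{Walks and smoothing.}
Section~\ref{sec:layered} finds even covers as pairs of walks with the same boundary, as in the Kikuchi-graph arguments of \cite{GKM22,HKM23}. Running a walk until its endpoint hides its sign is related to code smoothing \cite{BLVW19}. The product of noise rate and subsystem size also governs the low-noise search algorithms of \cite{CSZ25}, which use much larger subsystems.

\section{Technical Overview}

\paragraph{The task.}
Let $E$ be the set of parities violated by a satisfying assignment. It is unknown, and we use only that it has density at most $\eta$. It must meet every inconsistent even cover. We therefore want a list of such covers, with a proof that every set of density $\eta$ misses one of them.

\paragraph{Moments in place of packing.}
Draw a cover $C$ from the list and let $X=|C\cap E|$. The packing argument uses only $\E X<1$. If $X$ were Poisson with mean $\lambda=\eta\ell$, it would vanish with probability $e^{-\lambda}$, and $O(\lambda)$ moments would prove this by inclusion--exclusion. Those moments depend only on how often each small set of constraints appears in the list. The verifier can compute these frequencies.

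\paragraph{Rooted counts.}
The constraints in a cover cannot be independent, because each variable must occur twice. We show that, in a hypergraph with good spectral expansion, only adjacent pairs affect the limiting moments. The remaining work is to show that covers containing a prescribed small forest have the expected frequency, for all forests at once. These are rooted versions of Mao's statistic. An overlap estimate controls their high-degree part through a second moment and their low-degree part through higher moments.

\paragraph{Layered families.}
For large $\lambda$, inclusion--exclusion needs accuracy $e^{-O(\lambda)}$, which these estimates do not provide. We switch to a reference distribution that the verifier can compute itself. It is generated by a chain of constantly many layers, each of width about $n^\varepsilon\ell$. Every layer adds entropy while the boundary stays small. A typical output therefore has many partners with the same boundary and either sign. The witness lists such pairs, and a positive semidefiniteness test shows that some pair misses $E$ entirely.

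\section{Preliminaries}

\paragraph{Basic notation.}
A 3-XOR instance is a list of constraints $x_ux_vx_z=b_\alpha$ over $x\in\{\pm1\}^n$. For a set $F$ of constraints, $\partial F$ is the set of variables occurring an odd number of times, and $b(F)=\prod_{\alpha\in F}b_\alpha$. If $x$ satisfies all of $F$, then $b(F)=\prod_{u\in\partial F}x_u$. Hence no assignment satisfies an \emph{inconsistent even cover}, meaning a set with $\partial F=\emptyset$ and $b(F)=-1$.

We write $(n)_s=n(n-1)\cdots(n-s+1)\ge(n/e)^s$, and ``w.h.p.'' means with probability $1-o(1)$. Our verifiers reject when $n$ is below a constant depending on $\varepsilon$, so we always assume that $n$ is large.

For integers $X,D\ge0$, put $P_D(X)=\sum_{j\le D}(-1)^j\binom Xj$. For $X\ge1$ this equals $(-1)^D\binom{X-1}{D}$. This gives the Bonferroni inequalities
\begin{equation}\label{eq:bonf}
|P_D(X)-\one[X=0]|\le\binom X{D+1},
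\qquad
P_D(X)\le\one[X=0]\quad\text{for odd }D.
\end{equation}

\subsection{From clauses to parities}

Give a literal the value $+1$ if it is true and $-1$ otherwise. To a clause with literals $l_1,l_2,l_3$ associate the parity $l_1l_2l_3=1$. In a random formula, the signs $b_\alpha$ of these parities are uniform and independent of the triples. The next lemma is the first step of \cite{FKO06}, proved here with a different certificate.

\begin{lemma}\label{lem:imbalance}
Let $n\le m\le n^2$. W.h.p.\ there is a certificate, checkable in polynomial time, that every satisfying assignment violates at most $C\sqrt{mn}$ parities, where $C$ is absolute.
\end{lemma}

\begin{proof}
On a satisfied clause, the indicator that its parity fails is
\[
\tfrac12(l_1+l_2+l_3-l_1l_2-l_1l_3-l_2l_3).
\]
Write the sum over all clauses as $y^\top My$, where $y=(1,x)$ and $M$ is symmetric. For fixed $y,y'\in\{\pm1\}^{n+1}$, the number $y^\top My'$ is a sum of $m$ independent bounded variables of mean zero. Hoeffding's inequality and a union bound give $\max_{y,y'}y^\top My'=O(\sqrt{mn})$ w.h.p. By Grothendieck's inequality (see \cite{AN06}), the semidefinite relaxation of this maximum is also $O(\sqrt{mn})$. By duality, there is a diagonal matrix $W\succeq M$ of trace $O(\sqrt{mn})$. Rounding its entries up to integers gives the certificate.
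\end{proof}

\subsection{Equivalence of the sampling models}\label{sec:models}

We use two models of 3-XOR, both with independent uniform signs. In the \emph{Bernoulli model}, each $3$-set is present independently with probability $p=m/\binom n3$. In the \emph{ordered model}, there are $m$ independent uniform triples in $[n]^3$.

Let $n\le m\le\lceil n^{7/5}\rceil$. The parities of a random formula can be coupled with either model so that they differ in at most $\sqrt{mn}$ constraints w.h.p. For the Bernoulli model, repeated triples are absent w.h.p., and the number of constraints fluctuates by $O(\sqrt m\log n)$. For the ordered model, only the $O((m/n)\log n)$ triples with a repeated variable need to change. The witness includes the coupled instance, and the verifier counts the differences.

Set $\eta=C_0\sqrt{n/m}$, where $C_0=C+1$. By Lemma~\ref{lem:imbalance}, it remains to certify, in either model, that
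\begin{equation}\label{eq:goal}
\text{every assignment violates more than $\eta m$ constraints.}
\end{equation}

\subsection{Two known results}

A \emph{pairing} on $N$ nodes, with $N$ even, is a perfect matching of $3N$ ports, three at each node. It defines a cubic multigraph.

\begin{fact}[\cite{Bol80,Wor81,Bol88}]\label{fact:cubic}
There is an absolute constant $0<h\le1$ with the following property. For each fixed $g\ge2$, a uniform pairing has probability bounded away from zero, as $N\to\infty$, of satisfying both conditions below:
\begin{enumerate}
\item its girth is greater than $g$;
\item every set $A$ of nodes with $1\le|A|\le N/2$ has at least $\max\{3,h|A|\}$ outgoing edges.
\end{enumerate}
\end{fact}

Indeed, the first event has positive limiting probability, and a random simple cubic graph is w.h.p.\ $3$-connected and an expander. We call such pairings \emph{good}.

\begin{fact}[Harsha--Srinivasan \cite{HS19}, strengthening \cite{Bra10}]\label{fact:ac0}
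Consider an AND/OR/NOT circuit of size $s$ and depth $\Delta$ with unbounded fan-in. Its acceptance probability under any $r$-wise independent distribution of uniform bits is within $\delta$ of that under fully independent bits, for some $r=(\log s)^{O(\Delta)}\log(1/\delta)$.
\end{fact}

An explicit $r$-wise independent sample space on $n^{O(1)}$ bits has size $n^{O(r)}$, by polynomial evaluation over a finite field.

\section{Hypergraph Family and Polynomial-Size Witnesses}\label{sec:poly}

In this section $m=\lceil\varepsilon n^{7/5}\rceil$, and $G$ is the set of triples in the Bernoulli model. Put $d=3m/n$. Let $K$ be a large absolute constant, and let $N=\Theta(n^{1/5})$ be the least even integer with $N\ge Kn^3/m^2$. Set
\[
\lambda=2C_0K\varepsilon^{-5/2}\ge\eta N,\qquad R=\lceil 6/h\rceil+1,\qquad g=(D+1)R,
\]
where $D$ is the least odd integer with $D\ge22\lambda+2$. Implicit constants may depend on $\varepsilon$ unless we call them absolute.

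\subsection{The hypergraph family}

Call a set $\Psi$ of triples \emph{admissible} if each variable lies in at most two of them and any two share at most one variable. Its \emph{dual graph} has the triples as nodes and the shared variables as edges. Let $s(\Psi)$ be the number of edges, so that $3|\Psi|=2s(\Psi)+|\partial\Psi|$. Define
\begin{equation}\label{eq:weight}
\omega(\Psi)=\Bigl(\frac Nm\Bigr)^{|\Psi|}\Bigl(\frac n{3N}\Bigr)^{s(\Psi)}
=\kappa^{|\Psi|}\Bigl(\frac{3N}n\Bigr)^{|\partial\Psi|/2},
\qquad
\kappa=\frac Nm\Bigl(\frac n{3N}\Bigr)^{3/2}\le K^{-1/2}.
\end{equation}

\begin{definition}
A \emph{cover} is an admissible set of $N$ triples whose dual graph is cubic and has girth greater than $g$. The family $\cC$ consists of all covers on $[n]$ whose dual graph also satisfies condition~(2) of Fact~\ref{fact:cubic}.
\end{definition}

\begin{definition}
A \emph{forest} is an admissible set of at most $DR$ triples with acyclic dual graph. Its \emph{leaves} are its nodes of degree at most one. It is \emph{simple} if each component has at most two nodes. A set $\Phi$ is \emph{closed in} a cover $C$ if $\Phi\subseteq C$, and every path in $C$ with at most $R$ edges and both ends in $\Phi$ lies in $\Phi$.
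\end{definition}

For a forest, $\omega$ is the product of one factor $N/m$ per component and one factor $1/d$ per edge. In particular, $m^{-DR}\le\omega(\Phi)\le1$.

\begin{lemma}\label{lem:closure}
Let $C$ be a cover and let $T\subseteq C$ have $|T|\le D$. The smallest closed superset of $T$ is a forest whose leaves lie in $T$.
\end{lemma}

\begin{proof}
Start from $T$. While the current set is not closed, add a path with at most $R$ edges whose ends are in the set and whose nonempty interior is outside it. As long as the set has at most $DR$ nodes, the girth forces the two ends to lie in different components. So there are at most $D-1$ steps, and the size never exceeds $D+(D-1)(R-1)\le DR$. The result is acyclic by the girth bound. Every added node has two neighbors in it, and lies in every closed superset of $T$.
\end{proof}

Let $\mathbf C$ be uniform in $\cC$. For a forest $\Phi$, write
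\[
q_\Phi=p^{-|\Phi|}\Pr[\Phi\text{ is closed in }\mathbf C].
\]

\begin{lemma}\label{lem:count}
If $K$ is a sufficiently large absolute constant, then:
\begin{enumerate}
\item $Z_0:=|\cC|p^N\ge e^N$;
\item $p^{-|\Psi|}\Pr[\Psi\subseteq\mathbf C]\le O(1)\cdot36^{|\Psi|}\omega(\Psi)$ for every admissible $\Psi$;
\item $q_\Phi=(1+O(1/N))\,\omega(\Phi)$ for every simple forest $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a uniform good pairing and label its edges by distinct uniform variables. Each member of $\cC$ arises in exactly $N!\,6^N$ ways, so this samples $\mathbf C$. Using Fact~\ref{fact:cubic} and $p\ge6m/n^3$,
\[
Z_0=\Omega(1)\,\frac{(3N-1)!!\,(n)_{3N/2}\,p^N}{N!\,6^N}\ge\Omega(1)\,(c\sqrt K)^N
\]
for an absolute $c>0$. This proves (1).

For (2), write $\psi=|\Psi|$ and $s=s(\Psi)$. There are at most $(6N)^\psi$ ways to place the triples on nodes and their variables on ports. A uniform pairing contains the $s$ required pairs with probability
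\[
\prod_{i<s}(3N-1-2i)^{-1}\le1/(3N/2)_s\le(2e/3N)^s.
\]
Conditioning on goodness costs a constant factor. The $3\psi-s$ labels are correct with probability at most $(2/n)^{3\psi-s}$. Multiplying by $p^{-\psi}$ gives $O(1)\,8^\psi e^s\omega(\Psi)$, and $8e^{3/2}<36$.

For (3), suppose $\Phi$ has $a$ isolated nodes and $b$ two-node components. In any good pairing, an isolated node has $6N$ placements and a two-node component has $12N$. All but an $O(1/N)$ fraction of joint placements put the components at distances greater than $R$, which makes $\Phi$ closed. The labels are correct with probability $1/(n)_{3a+5b}$. Thus
\[
q_\Phi=(1+O(1/N))\,(N/m)^a\bigl(Nn/3m^2\bigr)^b,
\]
as claimed.
\end{proof}

\subsection{The verifier}

The witness is a nonempty list of covers. Let $\mu(\Phi)$ be the fraction of listed covers in which $\Phi$ is closed. Let $A$ be the matrix with zero diagonal whose $(u,v)$ entry is the number of triples of $G$ containing $u$ and $v$, divided by $2d$. Let $J$ be the all-ones matrix. The verifier checks three conditions.

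\begin{enumerate}
\item[(V1)] Every variable lies in at most $2d$ triples, and $\|A-J/n\|\le n^{-1/10}$.
\item[(V2)] Every listed set is a cover contained in $G$, with sign $-1$.
\item[(V3)] Every forest $\Phi\subseteq G$ has $\mu(\Phi)\le(\log n)\,\omega(\Phi)$. Every simple one has $|\mu(\Phi)-\omega(\Phi)|\le\omega(\Phi)/\log n$.
\end{enumerate}

It does not need to check that the dual graphs are expanders.

\begin{lemma}[Soundness]\label{lem:sound1}
If (V1)--(V3) hold, then so does \eqref{eq:goal}.
\end{lemma}

\begin{proof}
Fix $E\subseteq G$ with $|E|\le\eta m$. Draw $C$ from the list and put $X=|C\cap E|$. It suffices to prove $\Pr[X=0]>0$. All error terms below are uniform in $G$ and $E$.

The moment $\E\binom Xj$, for $j\le D$, counts the $j$-sets $T\subseteq C\cap E$. Classify them by their closure $\Phi$. If $\Phi$ is simple, then $\Phi=T$ by Lemma~\ref{lem:closure}. Hence
\begin{equation}\label{eq:split}
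0\le\E\binom Xj-\sum_{\substack{\Phi\subseteq E\text{ simple}\\|\Phi|=j}}\mu(\Phi)
\le2^{DR}\sum_{\substack{\Phi\subseteq G\text{ not simple}\\\text{leaves in }E}}\mu(\Phi).
\end{equation}

\emph{Forests that are not simple.}
The total weight of the trees with a leaf in $E$ is $O(1)$. Indeed, that leaf contributes $|E|N/m\le\lambda$, and each further node has $O(d)$ choices and a factor $1/d$.

A tree with at least three nodes has two leaves joined by a path with $r\ge1$ interior nodes. Let $y\in\mathbb R^n$ be the degree vector of $E$. Then $\|y\|_1=3|E|$ and $\|y\|_2^2\le6d|E|$. The number of such paths with both ends in $E$ is at most $(2d)^ry^\top A^ry$. By (V1), $\|A^r-J/n\|=O(n^{-1/10})$. The total weight of these trees is therefore at most
\[
O(1)\,\frac N{md}\Bigl(\frac{9|E|^2}n+n^{-1/10}d|E|\Bigr)=O(\eta+n^{-1/10}).
\]
Weights multiply over components, and there are $O(1)$ forest shapes. By (V3), the right side of \eqref{eq:split} is $o(1)$.

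\emph{Simple forests.}
Let $\lambda_1$ and $\lambda_2$ be the total weights of the one-node and two-node trees contained in $E$. Then $\lambda_1\le\lambda$, and the degree bound gives $\lambda_2\le3\lambda_1$. The trees with at most two nodes that contain a given variable have total weight $O(N/n)$. So requiring components to be variable-disjoint changes the sum by $o(1)$. By (V3),
\[
\E\binom Xj=c_j+o(1),
\qquad\text{where}\quad
\sum_{j\ge0}c_jt^j=\exp(\lambda_1t+\lambda_2t^2).
\]
Taking $t=2$ gives $\sum_{j>D}c_j\le2^{-D}e^{14\lambda}\le e^{-\lambda}/4$. Taking $t=-1$ and using \eqref{eq:bonf},
\[
\Pr[X=0]\ge e^{-\lambda_1+\lambda_2}-e^{-\lambda}/4-o(1)>0.\qedhere
\]
\end{proof}

\subsection{Statistical analysis of rooted counts}

Fix a forest $\Phi$. For a set $F$ of triples disjoint from $\Phi$, put
\[
q_\Phi(F)=p^{-|\Phi|}\Pr[\Phi\text{ is closed in }\mathbf C,\ F\subseteq\mathbf C].
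\]
The next lemma bounds the effect of overlaps on the rooted count.

\begin{lemma}[Overlaps]\label{lem:overlap}
Let $K$ be a sufficiently large absolute constant, put $c_1=h/10$, and fix $\Delta$. Let $U$ be a set of at most $\Delta N$ triples in which each variable occurs at most $\Delta$ times. Then, for $1\le f\le N/2$,
\[
\sum_{F\subseteq U\setminus\Phi,\ |F|=f}q_\Phi(F)\,p^{-f}\le n^{-c_1f}\omega(\Phi).
\]
If $U$ is a cover, the corresponding sum over all $|F|>N/2$ is at most $e^{-N}\omega(\Phi)$.
\end{lemma}

\begin{lemma}[Concentration]\label{lem:conc}
W.h.p., $G$ contains inconsistent members of $\cC$, and the following holds for every forest $\Phi\subseteq G$. The fraction of those members in which $\Phi$ is closed equals $q_\Phi+O(n^{-c_1/4})\,\omega(\Phi)$.
\end{lemma}

Both proofs are in Appendix~\ref{app}.

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
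Keep the first $\lceil\varepsilon n^{7/5}\rceil$ clauses and pass to the Bernoulli model as in Section~\ref{sec:models}. The degree bound in (V1) holds w.h.p.\ by Chernoff's inequality. We have $\E A=(J-I)/(n-1)$, and the matrix Bernstein inequality gives $\|A-\E A\|=O(\sqrt{\log n/d})$ w.h.p. So (V1) holds.

Suppose the conclusion of Lemma~\ref{lem:conc} holds. Sample $m^{3DR}$ independent uniform inconsistent members of $\cC$ contained in $G$. Since $\omega(\Phi)\ge m^{-DR}$, Hoeffding's inequality shows that w.h.p.\ every empirical frequency is within $\omega(\Phi)/\log^2n$ of its mean. By Lemma~\ref{lem:count}(2) and (3), such a list satisfies (V3).

The list has size $n^{O(DR)}$ and is checked in time $n^{O(DR)}$, with absolute constants in the exponent. Finally, $DR=O(\varepsilon^{-5/2})$, and Lemma~\ref{lem:sound1} gives soundness.
\end{proof}

\section{Layered Families and Subexponential Witnesses}\label{sec:layered}

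Fix $0<\varepsilon<1/10$ and assume $n^{1+2\varepsilon}\le m\le n^{7/5}$. We work in the ordered model, so each constraint has a first, a middle and a last variable.

\subsection{The layered sampler}

Set $c_0=1/4000$ and $L=\lceil4/(c_0\varepsilon)\rceil$. Split the constraints into $L2^L$ blocks of equal size $m'$, discarding the remainder. In this section put
\[
d=m'/n,\qquad
\theta=2^{-\lceil\varepsilon\log_2n\rceil},\qquad
w=\Bigl\lfloor\frac n{20\,\theta d^2}\Bigr\rfloor=\Theta\Bigl(\frac{n^{3+\varepsilon}}{m^2}\Bigr).
\]
Then $w\ge n^{1/5}$ and $wd=o(n)$. Call the instance \emph{regular} if, in every block, every variable occurs between $d/2$ and $2d$ times in each of the three positions. This holds w.h.p.

The sampler moves particles between variables. There are $2^L$ groups of $w$ particles, indexed by $\{0,1\}^L$. A \emph{start} is a vector $\sigma\in\mathbb Z_n^{\{0,1\}^L}$. It places the particles of group $u$ on $\sigma_u+1,\dots,\sigma_u+w$, modulo $n$.

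There are $L$ rounds. In round $i$, each pair of groups differing only in bit $i$ forms a \emph{gate}. Its left group is the one with that bit equal to zero. Each gate has its own left block and right block. Every constraint of a left block is \emph{marked} independently with probability $\theta$, and the marks are the sampler's only randomness.

A particle is \emph{active} if no other particle of its group occupies the same variable. A gate acts as follows.

\begin{enumerate}
\item A constraint of the left or right block is \emph{live} if its first variable is occupied by an active particle of the corresponding group. It then \emph{belongs} to that particle.
\item A \emph{hit} is a marked live left constraint whose middle variable is the middle variable of exactly one live right constraint.
\item A left particle with exactly one hit \emph{proposes} to the particle owning that right constraint.
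\item If a right particle receives exactly one proposal, a \emph{move} is performed. Both constraints are added to the output, and each of the two particles goes to the last variable of its constraint.
\end{enumerate}

Let $F$ be the output set and $\nu_\sigma$ its law. Different moves use different constraints. The middle variables cancel in pairs, so $\partial F$ is determined by the initial and final positions. For fixed $\sigma$ it therefore takes at most $n^{2^Lw}$ values. Also, all left constraints of $F$ are marked, so
\begin{equation}\label{eq:entropy}
\nu_\sigma(F)\le\theta^{|F|/2}.
\end{equation}

Each mark is an AND of $O(\log n)$ uniform bits. Encode the position of each particle by $n$ indicator bits. Each round is then computed by a circuit of constant depth and polynomial size. By Fact~\ref{fact:ac0}, for any set $T$ of constraints, $\Pr_{\nu_\sigma}[T\subseteq F]$ can be computed to within $\delta\le1/2$ deterministically, in time
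\begin{equation}\label{eq:time}
\exp\bigl((\log n)^{O(L)}\log(1/\delta)\bigr).
\end{equation}

\subsection{Statistical analysis of the sampler}

The first lemma holds for every regular instance, which is what soundness requires.

\begin{lemma}\label{lem:avoid}
There are parameters $\Lambda\ge10$ and $D\ge10\Lambda$, both $O(\eta w)$, with the following property. For every regular instance and every set $E$ of at most $\eta m$ constraints, there is a start $\sigma$ for which $X=|F\cap E|$ satisfies
\[
\Pr_{\nu_\sigma}[X=0]\ge e^{-2\Lambda},
\qquad
\E_{\nu_\sigma}\binom X{D+1}^2\le e^{-10\Lambda}.
\]
\end{lemma}

\begin{proof}
We enumerate the possible ancestries of a move. A \emph{tree} at a gate of round $i$ consists of a left and a right constraint of that gate with the same middle variable, together with time-$(i-1)$ histories for their first variables in the two groups. The two constraints form its \emph{top pair}.

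Histories are defined recursively. At time $0$, the variable $v$ has one empty history in group $u$ if a particle of $u$ starts there, and none otherwise. A time-$i$ history for $(u,v)$ is either a time-$(i-1)$ history for $(u,v)$, or a tree at the round-$i$ gate of $u$ whose top constraint on the side of $u$ has last variable $v$.

The two histories in a tree involve disjoint subcubes of groups. So they use different gates and depend on disjoint coordinates of $\sigma$. Give a tree or history weight $\theta^t$, where $t$ is its number of left constraints. This is the probability that all of them are marked. Every performed move has a tree, its actual ancestry, in which this happens.

Let $h_i$ be the maximum over $(u,v)$ of the total weight of time-$i$ histories, averaged over uniform $\sigma$. Regularity and independence give
\[
h_0=w/n,\qquad h_i\le h_{i-1}+4d^2\theta h_{i-1}^2.
\]
Since $d^2\theta w/n\le1/20$ and $L$ is fixed, $h_L=O(w/n)$. The trees whose top pair contains a given constraint thus have average total weight at most $2d\theta h_L^2=O(w/m)$.

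Call a tree \emph{bad} if its top pair meets $E$. For some $\sigma$, the bad trees have total weight at most $\Lambda=O(\eta w)$, with a constant independent of the instance and of $E$. As $\eta w\to\infty$, we may take $\Lambda\ge10$.

If no bad tree is fully marked, then $X=0$. These are decreasing events, each of probability at least $1/2$. Harris's inequality \cite{Har60} gives $\Pr[X=0]\ge e^{-2\Lambda}$.

For the upper tail we use disjoint occurrences, as in \cite{ET90}. A performed move has at most $2^L$ moves in its ancestry and lies in at most $2^L$ ancestries. Let $Y$ be the largest number of fully marked bad trees with disjoint sets of left constraints. Greedy selection gives $X\le BY$, where $B=2\cdot4^L$. A union bound gives $\Pr[Y\ge s]\le\Lambda^s/s!$. Taking $D=\lceil30B4^B\Lambda\rceil$,
\[
\E\binom X{D+1}^2\le\sum_{s>D/B}4^{Bs}\frac{\Lambda^s}{s!}
\le\sum_{s>D/B}(e/30)^s\le e^{-10\Lambda}.\qedhere
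\]
\end{proof}

The next two lemmas use the randomness of the instance.

\begin{lemma}\label{lem:moves}
Condition on the first variables of all constraints, and assume that they satisfy the regularity bounds. For every start, with probability at least $1-e^{-\Omega(w)}$ over the remaining variables and the marks, every gate performs at least $c_0w$ moves.
\end{lemma}

The proof is in Appendix~\ref{app:moves}.

\begin{lemma}[The boundary hides the sign]\label{lem:hide}
W.h.p., for every start $\sigma$ and every $T$ with $|T|\le2D+2$,
\[
\Delta_{\sigma,T}:=\sum_S\Bigl|\sum_{F\supseteq T,\ \partial F=S}\nu_\sigma(F)\,b(F)\Bigr|\le e^{-\Omega(w)}.
\]
\end{lemma}

\begin{proof}
Condition as in Lemma~\ref{lem:moves}. Call $F$ \emph{large} if $|F|/2\ge c_0wL2^{L-1}$. The expected $\nu_\sigma$-mass of the other outputs is $e^{-\Omega(w)}$. By \eqref{eq:entropy} and the choice of $L$, a large $F$ has $\nu_\sigma(F)\le n^{-2^{L+1}w}$.

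The law $\nu_\sigma$ does not depend on the signs, and the characters $b(F)$ are orthonormal. By Cauchy--Schwarz, the expected contribution of large outputs is at most
\[
\sum_S\Bigl(\sum_{\text{large }F:\ \partial F=S}\nu_\sigma(F)^2\Bigr)^{1/2}
\le\bigl(n^{2^Lw}\,n^{-2^{L+1}w}\bigr)^{1/2}.
\]
Hence $\E\Delta_{\sigma,T}\le e^{-\Omega(w)}$. There are $n^{O(D)}$ choices of $(\sigma,T)$, and $D\log n=O(\eta w\log n)=o(w)$. Markov's inequality and a union bound finish the proof.
\end{proof}

\subsection{The verifier}

Put $\delta=m^{-5(D+1)}$. For each start $\sigma$, the witness contains a nonempty list of pairs $(F,F')$ of sets of constraints. Let $M(T,T')$ be the fraction of that list with $T\subseteq F$ and $T'\subseteq F'$. The verifier computes estimates $\widehat\nu_\sigma(T)$ within $\delta$ of $\Pr_{\nu_\sigma}[T\subseteq F]$. It checks that the instance is regular and, for each $\sigma$, that the following hold.

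\begin{enumerate}
\item[(W1)] The list is invariant under exchanging $F$ and $F'$. Every pair has $\partial F=\partial F'$ and $b(F)\ne b(F')$.
\item[(W2)] $|M(T,\emptyset)-\widehat\nu_\sigma(T)|\le2\delta$ whenever $|T|\le2D+2$.
\item[(W3)] The matrix $M(T,T')-M(T,\emptyset)M(\emptyset,T')$, indexed by sets of size at most $D$, has no eigenvalue below $-m^{-3(D+1)}$.
\end{enumerate}

\begin{lemma}[Soundness]\label{lem:sound2}
If the verifier accepts, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
Suppose an assignment violates a set $E$ of at most $\eta m$ constraints. Take $\sigma$ from Lemma~\ref{lem:avoid}, and draw $(F,F')$ from its list. Write $X=|F\cap E|$, $P=P_D(X)$ and $Q=\binom X{D+1}$. Define $X',P',Q'$ in the same way from $F'$.

Both $P$ and $Q^2$ are signed sums of at most $m^{2D+2}$ indicators $\one[T\subseteq F]$ with $|T|\le2D+2$. By (W2), their means over the list differ from their means under $\nu_\sigma$ by at most $3\delta m^{2D+2}\le e^{-10\Lambda}$. Lemma~\ref{lem:avoid} and \eqref{eq:bonf} give
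\[
\E Q^2\le2e^{-10\Lambda},
\qquad
\E P\ge e^{-2\Lambda}-e^{-5\Lambda}-e^{-10\Lambda}\ge\tfrac12e^{-2\Lambda}.
\]
The coefficient vector of $P$ has squared norm at most $m^{D+1}$. So (W3) gives
\[
\E[PP']\ge(\E P)^2-m^{-2(D+1)}\ge\tfrac15e^{-4\Lambda}.
\]
By (W1), $X$ and $X'$ are never both zero. Then \eqref{eq:bonf} implies $|PP'|\le Q+Q'+QQ'$, and hence $\E[PP']\le3e^{-5\Lambda}$. Since $\Lambda\ge10$, this is a contradiction.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:subexp}]
First let $m\ge n^{1+2\varepsilon}$, and pass to the ordered model. W.h.p.\ the instance is regular and Lemma~\ref{lem:hide} applies. Fix $\sigma$.

Draw $F$ from $\nu_\sigma$. Then draw $F'$ from $\nu_\sigma$ conditioned on $\partial F'=\partial F$. Let $M_0(T,T')$ be the probability that $T\subseteq F$ and $T'\subseteq F'$. We have $M_0(T,\emptyset)=\Pr_{\nu_\sigma}[T\subseteq F]$. The matrix in (W3) formed from $M_0$ is the covariance matrix of the variables $\Pr[T\subseteq F\mid\partial F]$. It is therefore positive semidefinite.

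Now multiply the law of the pair by $1-b(F)b(F')$. The resulting measure is nonnegative, symmetric, and supported on pairs of opposite signs. Each entry $M_0(T,T')$ changes by
\[
\Bigl|\E\Bigl[\E\bigl[b(F)\one[T\subseteq F]\mid\partial F\bigr]\;\E\bigl[b(F')\one[T'\subseteq F']\mid\partial F\bigr]\Bigr]\Bigr|
\le\Delta_{\sigma,T}=o(\delta).
\]
This includes the total mass, which is the entry $T=T'=\emptyset$. Normalize the measure, sample $\delta^{-3}$ pairs, and add their reversals. By Hoeffding's inequality, some such list has all the required entries of $M$ within $\delta$ of $M_0$.

This list satisfies (W1) and (W2). The matrix in (W3) has at most $m^{D+1}$ rows, and each entry has moved by at most $4\delta$. So (W3) holds as well.

Soundness is Lemma~\ref{lem:sound2}. By \eqref{eq:time}, the total time is
\[
\exp\bigl(D(\log n)^{O(L)}\bigr)\le\exp\bigl(O(n^{7/2+2\varepsilon}/m^{5/2})\bigr).
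\]

If $6n\le m<n^{1+2\varepsilon}$, the formula is unsatisfiable w.h.p.\ because $2^n(7/8)^m\to0$. The verifier tries all assignments, which takes time $\exp(O(n))\le\exp(O(n^{7/2+5\varepsilon}/m^{5/2}))$. Replacing $\varepsilon$ by $\varepsilon/5$ completes the proof.
\end{proof}

\section{Discussion and Open Questions}

The main remaining question is whether polynomial-size witnesses exist at $m=o(n^{7/5})$. Our verifier examines sets of about $\eta\ell$ constraints, at cost $n^{O(\eta\ell)}$. A verifier of cost $2^{O(\eta\ell)}n^{O(1)}$ would gain a power of $\log n$ in the density.

We also expect, but have not proved, that the factor $n^\varepsilon$ in Theorem~\ref{thm:subexp} can be replaced by a power of $\log n$. It would be useful to know whether the tradeoff extends to smoothed formulas, and whether the witnesses can be expressed in $\mathsf{TC}^0$-Frege.

\appendix
\section{Postponed Proofs}\label{app}

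\subsection{Proof of Lemma~\ref{lem:overlap}}

We may assume $q_\Phi(F)>0$, so that some $C\in\cC$ contains $F$ and has $\Phi$ closed in it. By Lemma~\ref{lem:count}(2) and \eqref{eq:weight},
\begin{equation}\label{eq:over}
q_\Phi(F)p^{-|F|}\le O(1)\,\omega(\Phi)\,(36\kappa)^{|F|}
\Bigl(\frac{3N}n\Bigr)^{(|\partial(\Phi\cup F)|-|\partial\Phi|)/2}.
\end{equation}
Choose $K$ so that $36\kappa\le e^{-6}$. If $U$ is a cover, the sets with $|F|>N/2$ contribute at most $2^Ne^{-3N}n^{O(1)}\omega(\Phi)$. This proves the second claim.

Now let $|F|=f\le N/2$. Write $F_1,F_2,\dots$ for its components, and let $a_i$ be the number of edges between $F_i$ and $\Phi$. Then
\[
|\partial(\Phi\cup F)|-|\partial\Phi|=\sum_i(|\partial F_i|-2a_i),
\qquad
|\partial F_i|\ge\max\{3,h|F_i|\}.
\]
We claim that $2a_i\le\frac23|\partial F_i|$. This is immediate if $a_i\le1$.

Suppose $a_i\ge2$, and consider the ends in $F_i$ of the $a_i$ edges. They are at pairwise distance at least $R-1$ within $F_i$. Otherwise there would be a cycle of length at most $R$, or a path of length at most $R$ that leaves and re-enters $\Phi$. The balls in $F_i$ of radius $\lfloor(R-2)/2\rfloor$ around these ends are thus disjoint, and each has at least $(R-1)/2\ge3/h$ nodes. So $a_i\le h|F_i|/3\le|\partial F_i|/3$, which proves the claim.

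Put $\zeta=(3N/n)^{h/6}=O(n^{-2h/15})$. By the claim, $F_i$ contributes at most $\zeta^{|F_i|}$ to the last factor in \eqref{eq:over}. If $a_i=0$, it contributes at most
\[
\zeta^{|F_i|}(3N/n)^{|\partial F_i|/3}\le\zeta^{|F_i|}/N,
\]
since $3N^2\le n$.

A triple of $U$ meets at most $3\Delta$ others. So at most $(3e\Delta)^t$ connected $t$-sets contain it. A component that meets a variable of $\Phi$ contains one of $O(\Delta)$ triples. Any other component contains one of $\Delta N$ triples, and it has the extra factor $1/N$. There are at most $2^f$ sequences of component sizes. The sum is therefore at most $(O_\Delta(1)\,\zeta)^f\omega(\Phi)\le n^{-c_1f}\omega(\Phi)$. \qed

\subsection{Proof of Lemma~\ref{lem:conc}}

Fix a forest $\Phi$, possibly empty, and condition on $\Phi\subseteq G$. Write $\omega=\omega(\Phi)$. Lemma~\ref{lem:count}(2) gives $q_\Phi=O(\omega)$, and we may assume $q_\Phi>0$.

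Let $Z_\Phi$ count the members of $\cC$ contained in $G$ in which $\Phi$ is closed. Let $\xi_\alpha$ be the indicator of $\alpha\in G$, and put $\chi_F=\prod_{\alpha\in F}(\xi_\alpha/p-1)$. Expanding each product of indicators gives
\[
Z_\Phi/Z_0=q_\Phi+\sum_{F\ne\emptyset}q_\Phi(F)\chi_F.
\]
Split the sum as $Y_{\le k}+Y_{>k}$ according to whether $|F|\le k$, where $k$ is a large constant. Let $\mathbf C_1,\mathbf C_2,\dots$ be independent copies of $\mathbf C$ conditioned on $\Phi$ being closed. Then $q_\Phi(F)=q_\Phi\Pr[F\subseteq\mathbf C_1]$.

\paragraph{The high-degree part.}
By orthogonality and Lemma~\ref{lem:overlap},
\[
\E Y_{>k}^2\le\sum_{|F|>k}q_\Phi(F)^2p^{-|F|}
=q_\Phi\,\E\sum_{F\subseteq\mathbf C_1\setminus\Phi,\ |F|>k}q_\Phi(F)p^{-|F|}
=O(n^{-c_1k})\,\omega^2.
\]

\paragraph{The low-degree part.}
We bound a moment of constant order $2t$ by adding one copy at a time, in the manner of \cite{JOR04}. The moment $\E(\xi_\alpha/p-1)^j$ vanishes for $j=1$, and has absolute value at most $p^{1-j}$ for $j\ge2$.

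Hence only those tuples $(F_1,\dots,F_{2t})$ contribute in which no triple occurs exactly once. For such a tuple, put $O_i=F_i\cap(F_1\cup\dots\cup F_{i-1})$. Then
\[
\Bigl|\E\prod_i\chi_{F_i}\Bigr|\le\prod_ip^{-|O_i|},
\qquad
\sum_i|O_i|\ge t,
\qquad
F_i\subseteq\bigcup_jO_j.
\]
The last inclusion shows that each sequence $(O_i)$ comes from $O_{k,t}(1)$ tuples. Therefore
\[
\E Y_{\le k}^{2t}\le O_{k,t}(1)\sum_{\substack{0\le o_1,\dots,o_{2t}\le k\\\sum_io_i\ge t}}
\E\prod_{i=1}^{2t}\Bigl(q_\Phi\sum_{\substack{O\subseteq\mathbf C_i\cap U_i\\|O|=o_i}}p^{-o_i}\Bigr),
\]
where $U_i=(\mathbf C_1\cup\dots\cup\mathbf C_{i-1})\setminus\Phi$.

Integrate out $\mathbf C_{2t},\dots,\mathbf C_1$ in that order. Given the earlier copies, the $i$th factor has expectation
\[
\sum_{O\subseteq U_i,\ |O|=o_i}q_\Phi(O)p^{-o_i}=O(n^{-c_1o_i})\,\omega,
\]
by Lemma~\ref{lem:overlap} with $\Delta=4t$ when $o_i\ge1$, and by $q_\Phi=O(\omega)$ when $o_i=0$. Thus $\E Y_{\le k}^{2t}=O_{k,t}(n^{-c_1t})\,\omega^{2t}$.

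For any constant $a$, we can now choose $k$ and $t$ so that Markov's inequality gives
\[
\Pr\bigl[\,|Z_\Phi/Z_0-q_\Phi|>2n^{-c_1/4}\omega\,\bigr]\le n^{-a}.
\]
The choice of $K$ did not depend on $k$ or $t$.

\paragraph{The signs.}
Let $Z_\Phi^b$ be the sum of $b(C)$ over the covers counted by $Z_\Phi$. Distinct covers give orthogonal characters, so $\E(Z_\Phi^b)^2=Z_0q_\Phi$. Since $Z_0\ge e^N$, we have $|Z_\Phi^b|\le e^{-N/4}Z_0$ except with probability $O(e^{-N/2})$.

Take $a>3DR+1$ and apply a union bound over all forests. For each forest contained in $G$, the required fraction is
\[
\frac{Z_\Phi-Z_\Phi^b}{Z_\emptyset-Z_\emptyset^b}=q_\Phi+O(n^{-c_1/4})\,\omega(\Phi),
\]
because $q_\emptyset=\omega(\emptyset)=1$. In particular, the denominator is positive. \qed

\subsection{Proof of Lemma~\ref{lem:moves}}\label{app:moves}

Reveal the instance round by round. The decisions at a gate do not depend on the last variables in its blocks. So each moved particle receives a fresh uniform position. It lands on a position already occupied by its group with probability at most $2w/n=o(1)$. Each such collision deactivates at most two particles, and each group makes at most $Lw$ steps. Except with probability $e^{-\Omega(w)}$, every group therefore has at least $w/2$ active particles throughout.

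Consider a gate whose groups have this property. It has between $wd/4$ and $2wd$ live right constraints. Their middle variables are independent and uniform, and $wd=o(n)$. Except with probability $e^{-\Omega(w)}$, the number of middle variables occurring exactly once among them lies in $[wd/8,2wd]$. Condition on such an outcome.

Put $\gamma=1/20$, so that $\gamma/2\le\theta wd^2/n\le\gamma$. The hits of different active left particles are now independent. The number of hits of each one is binomial, with a mean $\beta\in[\gamma/32,4\gamma]$. It therefore proposes with probability at least $\beta(1-\beta)\ge\gamma/40$.

Given its proposal, the probability that another particle proposes to the same right particle is at most
\[
w\cdot2d\cdot\theta\cdot2d/n\le4\gamma=1/5.
\]
The expected number of moves is thus at least $(w/2)(\gamma/40)(4/5)=w/2000$.

Changing the marks and middle variables belonging to one left particle changes the number of moves by at most two. By McDiarmid's inequality, the gate performs at least $w/4000$ moves except with probability $e^{-\Omega(w)}$. A union bound over the constantly many gates completes the proof. \qed

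\end{document}
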